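\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\quot}{\mathsf{Quot}}
\newcommand{\fX}{\mathfrak{X}}
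\newcommand{\vir}{\mathrm{vir}}
\newcommand{\qk}{\mathrm{QK}}
\newcommand{\qh}{\mathrm{QH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Quantum $K$-invariants as equivariant intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a duality that converts $K$-theoretic invariants of type $A$ flag varieties into cohomological ones. To a flag variety $X$ we attach a compactification $X^!$ of its tangent space, on which $\C^*$ acts by dilation. Every three-pointed genus-zero quantum $K$-invariant of Schubert varieties in $X$ is shown to be a single equivariant intersection number on a Quot scheme for $X^!$, with each Schubert variety replaced by the closure of its normal space. For a Grassmannian we have $X^!=X$, the duality of Quot schemes holds in every genus, and the localized quantum $K$-ring is isomorphic over $\Z$ to the localized equivariant quantum cohomology ring. This isomorphism deforms the strange duality of Hengelbrock and Postnikov.
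\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The quantum $K$-invariants of Givental \cite{Giv} and Lee \cite{Lee} are holomorphic Euler characteristics on moduli spaces of stable maps. For a flag variety they refine the Gromov--Witten invariants. When the rational curves meeting given Schubert varieties form a family of positive dimension, the Gromov--Witten invariant is zero, while the quantum $K$-invariant is the Euler characteristic of the structure sheaf of the family. The Riemann--Roch theorem of Givental and Tonita \cite{GT} determines the $K$-theoretic invariants from cohomological ones, by a recursion that involves descendants and all roots of unity.

The quantum $K$-ring of the Grassmannian was computed by Buch and Mihalcea \cite{BM}; see \cite{GK,GKM} for its description by lattice models and for the most recent formulas for its structure constants. Sinha and Zhang \cite{SZ1,SZ2} showed that each structure constant is one Euler characteristic on a Quot scheme of $\bP^1$, and that the Quot schemes of curves of all genera give the associated TQFT.

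In this paper, we show that each of these Euler characteristics is one intersection number on a different Quot scheme. No Todd class appears. The dimension of the family of curves is absorbed by the equivariant parameter of a $\C^*$-action, and the Schubert structure sheaves become fundamental classes of closures of linear spaces. In genus zero the result holds for all flag varieties of type $A$. For the Grassmannian, it says that quantum $K$-theory and $\C^*$-equivariant quantum cohomology are two descriptions of one ring. We begin with this statement.

\subsection{Quantum $K$-ring of the Grassmannian}\label{subsec:intro-ring}
Let $X=\Gr(r,N)$ with $0<r<N$, and put $k=N-r$. For a partition $\lambda$ in the $r\times k$ rectangle, let $\cO_\lambda\in K(X)$ be the Schubert structure sheaf of codimension $|\lambda|$, and let $\lambda^*$ be the complementary partition. The quantum $K$-product
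\[
\cO_\lambda\bullet\cO_\mu=\sum_{\nu,d}N_{\lambda,\mu}^{\nu,d}\,q^d\,\cO_\nu
\]
is a finite sum \cite{BM}, so it defines a ring $\qk^{\rm poly}(X)=K(X)\otimes\Z[q]$. We write $S$ for the tautological subbundle.

Now write $\C^N=B\oplus A$ with $\dim B=r$, and let $\C^*$ act with weight $0$ on $B$ and weight $1$ on $A$. The equivariant quantum cohomology $(\qh_{\C^*}(X),*)$ is an algebra over $\Z[t,Q]$, where $t$ is the equivariant parameter and $Q$ is the Novikov variable. On this side we call the tautological subbundle $V$, and we put
\[
\sfb=c_r(V^\vee),\qquad \sa=c_r(V^\vee\otimes\C_t),
\]
where $\C_t$ is the representation of weight one. The point $o=[B]$ has the neighbourhood $\Hom(B,A)$. Let $Z_\lambda\subset X$ be the closure of the linear space of matrices supported on the Young diagram of $\lambda$. It has \emph{dimension} $|\lambda|$.

\begin{theorem}\label{thm:ring}
The classes $\sa$, $\sfb$ and $[o]$ are units of $\qh_{\C^*}(X)[Q^{-1}]$, and there is an isomorphism of rings
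\[
\qk^{\rm poly}(X)\big[q^{-1},(\det S)^{-1}\big]\ \xrightarrow{\ \sim\ }\ \qh_{\C^*}(X)[Q^{-1}]\big/(t-1)
\]
such that
\[
\cO_\lambda\longmapsto\frac{[Z_\lambda]}{[o]},\qquad \det S\longmapsto\frac{\sfb}{\sa},\qquad q\longmapsto\frac{\sfb}{\sa}\,Q^{-1}.
\]
\end{theorem}

Restoring $t$ by homogeneity, we obtain the identity
\[
[Z_\lambda]*[Z_\mu]=\sum_{\nu,d}N_{\lambda,\mu}^{\nu,d}\;t^{|\nu|+Nd-|\lambda|-|\mu|}\Big(\frac{\sfb}{\sa Q}\Big)^{d}*[o]*[Z_\nu].
\]
At $t=0$ we have $\sa=\sfb$, and $[Z_\lambda]$ is the Schubert class $\sigma_{\lambda^*}$. What remains is the automorphism $\sigma_\lambda\mapsto\sigma_{\lambda^*}/[o]$, $Q\mapsto Q^{-1}$ of quantum cohomology, found by Hengelbrock \cite{He} and Postnikov \cite{Po} and called \emph{strange duality} in \cite{CMP}. Theorem~\ref{thm:ring} says that strange duality exchanges the $K$-theoretic deformation of quantum cohomology with the equivariant one.

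There is a classical counterpart. Suppose that the diagrams of $\lambda$ and $\mu$ fit in disjoint sets of rows and disjoint sets of columns of the rectangle. Let $Z_\lambda\oplus Z_\mu$ be the closure of the space of matrices supported on their union.

\begin{theorem}\label{thm:sum}
In $H^*_{\C^*}(X)$ we have
\[
[Z_\lambda\oplus Z_\mu]=\sum_\nu N_{\lambda,\mu}^{\nu,0}\;t^{|\nu|-|\lambda|-|\mu|}\,[Z_\nu].
\]
\end{theorem}

Thus the direct sum ring that Knutson and Lederer \cite{KL} defined on the $\C^*$-equivariant homology of Grassmannians multiplies the classes $[Z_\lambda]$ by Buch's $K$-theoretic Littlewood--Richardson rule \cite{Bu}. For example, $[Z_{(1)}\oplus Z_{(1)}]=[Z_{(2)}]+[Z_{(1,1)}]-t[Z_{(2,1)}]$.

\subsection{The dual of a flag variety}
Fix $0=r_0<r_1<\dots<r_m<r_{m+1}=N$ and put $n_j=r_j-r_{j-1}$. Let $X$ be the variety of flags $S_1\subset\dots\subset S_m\subset\C^N$ with $\dim S_j=r_j$.

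We index Schubert varieties by \emph{words}, that is, maps $w:\{1,\dots,N\}\to\{1,\dots,m+1\}$ taking each value $j$ exactly $n_j$ times. Put $I_j=\{i:w(i)\le j\}$, and let $\C^{I_j}\subset\C^N$ be the span of the basis vectors $\mathbf e_i$ with $i\in I_j$. The Schubert variety $X_w$ is the closure of the orbit of the flag $(\C^{I_j})_j$ under the upper triangular matrices, and $\cO_w$ is the class of its structure sheaf. Order the positions of each letter increasingly. Then the tangent space of $X$ at this flag becomes
\[
U=\bigoplus_{j<j'}\Hom(\C^{n_j},\C^{n_{j'}}),
\]
and the normal space of $X_w$ becomes the coordinate subspace
\[
U_w=\operatorname{span}\{\mathbf e_i\mapsto\mathbf e_{i'}\ :\ i<i',\ w(i)<w(i')\}\subset U.
\]
We write $|w|=\dim U_w=\operatorname{codim}X_w$.

\begin{definition}
For $1\le j\le m$, let $\C^*$ act with weight $0$ on $B_j=\C^{n_j}$ and with weight $1$ on $A_j=\C^{n_{j+1}}$. The \emph{dual variety} $X^!$ is the tower of Grassmann bundles parametrizing subspaces
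\[
V_j\subset V_{j-1}\oplus B_j\oplus A_j,\qquad \dim V_j=r_j\qquad(1\le j\le m,\ V_0=0).
\]
The open set on which all projections $V_j\to V_{j-1}\oplus B_j$ are isomorphisms is $\bigoplus_j\Hom(B_1\oplus\dots\oplus B_j,A_j)=U$. Let $Z_w\subset X^!$ be the closure of $U_w$.
\end{definition}

When $m=1$ we have $X^!=X$, and the $Z_w$ are the varieties $Z_\lambda$.

\subsection{Duality of Quot schemes}
For a smooth projective curve $C$ and $d\in\Z_{\ge0}^m$, the hyperquot scheme $\quot_d(C,X)$ parametrizes chains of subsheaves $S_1\subset\dots\subset S_m\subset\cO_C^{\oplus N}$, where $S_j$ has rank $r_j$ and degree $-d_j$. For $C=\bP^1$ it is smooth and irreducible \cite{CF}.

Let $\cB_j$ and $\cA_j$ be direct sums of line bundles on $C$, with $\C^*$-weights $0$ and $1$ respectively. The \emph{dual Quot scheme} $\quot^!_d(\cB,\cA)$ parametrizes subsheaves
\[
V_j\subset V_{j-1}\oplus\cB_j\oplus\cA_j\qquad\text{of rank $r_j$ and degree $+d_j$}.
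\]
It is projective and carries an equivariant virtual class. In Section~\ref{sec:prelim} we extend $\cO_w$ and $[Z_w]$ to tautological classes $\rO_w$ and $\rZ_w$ on the two Quot schemes. For a Grassmannian, $\rO_w$ is the stacky Schubert structure sheaf of \cite{SZ1}. The following is our main result.

\begin{theorem}\label{thm:main}
Let $X$ be a flag variety of type $A$, let $w_1,\dots,w_s$ be words, and put $d_0=d_{m+1}=0$. For $1\le j\le m+1$ choose a bundle $\cB_j$ on $\bP^1$ of rank $n_j$ and degree $d_j-d_{j-1}$, and put $\cA_j=\cB_{j+1}\otimes\cO(s-2)$. Then
\[
t^{\delta}\cdot\chi\big(\quot_d(\bP^1,X),\ \rO_{w_1}\cdots\rO_{w_s}\big)=\int_{[\quot^!_d(\cB,\cA)]^{\vir}}\rZ_{w_1}\cdots\rZ_{w_s},
\]
where $\delta=\dim\quot_d(\bP^1,X)-\sum_i|w_i|$. For $s=3$, the Euler characteristic on the left is the quantum $K$-invariant
\[
\langle\cO_{w_1},\cO_{w_2},\cO_{w_3}\rangle_{0,3,d}=\chi\Big(\overline M_{0,3}(X,d),\prod_i\mathrm{ev}_i^*\cO_{w_i}\Big).
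\]
\end{theorem}

The line bundle $\cO(s-2)$ is $\omega_{\bP^1}(p_1+\dots+p_s)$. Hence the dual Quot scheme contains, as an open set, the vector space of strictly triangular logarithmic Higgs fields on $\bigoplus_j\cB_j$. The insertion $\rZ_{w_i}$ asks that the residue at $p_i$ lie in $U_{w_i}$.

\begin{rem}
The duality is compatible with the level structure of Ruan and Zhang \cite{RZ}. A level $\ell_j$ with $-n_j<\ell_j<n_{j+1}$ moves $\ell_j$ dimensions from $A_j$ to $B_j$; see Theorem~\ref{thm:general}. Changing the level therefore keeps the variety $X^!$ and changes the $\C^*$-action on it.
\end{rem}

\subsection{Higher genus}
Let $X=\Gr(r,N)$, and let $C$ have genus $g$. Choose a symplectic basis $\xi_1,\dots,\xi_{2g}$ of $H^1(C)$, with $\xi_h\xi_{h+g}=[\mathrm{pt}]$. For the universal subsheaf $\cV$ on $\quot^!_d(\cB,\cA)\times C$, write
\[
c_r(\cV^\vee)\equiv\sfb+\sum_h\sfb_h\,\xi_h,\qquad c_r(\cV^\vee\otimes\C_t)\equiv\sa+\sum_h\sa_h\,\xi_h\pmod{[\mathrm{pt}]},
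\]
and put $\Omega=\prod_{h=1}^g(\sa\sfb-t\,\sfb_h\sa_{h+g})$.

\begin{theorem}\label{thm:genus}
Let $\lambda^1,\dots,\lambda^s$ be partitions in the $r\times k$ rectangle, and let $c\in\Z$. Let $\cB$ and $\cA$ be direct sums of $r$ and $k$ line bundles on $C$, with
\[
\deg\cB=g+d-c,\qquad\deg\cA=g-d+c+k(2g-2+s).
\]
Then, with $\delta=Nd-rk(g-1)-\sum_i|\lambda^i|$,
\[
t^\delta\cdot\chi^{\vir}\big(\quot_d(C,X),\ \rO_{\lambda^1}\cdots\rO_{\lambda^s}\cdot(\det\cS_p)^c\big)=\int_{[\quot_d^!(\cB,\cA)]^{\vir}}\Omega\cdot\rZ_{\lambda^1}\cdots\rZ_{\lambda^s}.
\]
\end{theorem}

Here $\cS_p$ is the universal subsheaf restricted to a point $p\in C$. Every coefficient of the TQFT of \cite{SZ1} has the form on the left, with $c$ the number of outgoing circles. In particular, \cite[Theorem 1.2]{SZ1} states that $N_{\lambda,\mu}^{\nu,d}=\chi(\quot_d(\bP^1,X),\rO_\lambda\rO_\mu\rO_{\nu^*}\det\cS_p)$. This gives:

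\begin{cor}
If $\cB$ and $\cA$ are bundles on $\bP^1$ of ranks $r$ and $k$ and degrees $d-1$ and $k-d+1$, then
\[
N_{\lambda,\mu}^{\nu,d}\;t^{|\nu|+Nd-|\lambda|-|\mu|}=\int_{[\quot^!_d(\cB,\cA)]^{\vir}}\rZ_\lambda\,\rZ_\mu\,\rZ_{\nu^*}.
\]
\end{cor}

\subsection{The change of variables}
All of the proofs use one substitution. Let $x$ be a $K$-theoretic Chern root of $S_j$ and $y$ a Chern root of $V_j^\vee$. In place of the Chern character, we set
\begin{equation}\label{eq:mobius}
x=\frac{y}{y+1}.
\end{equation}
A $K$-theoretic invariant is a contour integral around $x=1$, and the integrand has further poles at $x=0$ and $x=\infty$. The substitution sends these three points to $y=\infty$, $0$ and $-1$. The same contour now surrounds the two weights of a $\C^*$-action, and we identify the resulting integral, factor by factor, with an integral over the dual Quot scheme.

The closest earlier work is that of Gu, Guo, Mihalcea, Wen and Yan \cite{GGMWY}. They use physical arguments and abelianization to relate the quantum $K$-ring of the Grassmannian to a twisted variant of its quantum cohomology. The cohomology theory in Theorem~\ref{thm:ring} is untwisted.

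Several of our ingredients appear elsewhere. The Bethe equations of the quantum $K$-ring are given in \cite{GK}; see \cite{Guo} for other levels. In the coordinate $y$ they are the equations of the exclusion process on a ring \cite{GS,BL}, which Motegi and Sakai \cite{MS} related to Grothendieck polynomials. Berget, Eur, Spink and Tseng \cite{BEST} used a rational substitute for the Chern character on permutohedral varieties. Closures of coordinate spaces of matrices in the Grassmannian were studied by Liu \cite{Liu}. Our localization computations follow the method of Marian and Oprea \cite{MO}, as developed in \cite{SZ2,OSX}, and the contour integrals are of the kind used in gauge theory \cite{BZ}. Ontani, Sinha and Xu \cite{OSX} ask for a $K$-theoretic formula on hyperquot schemes and for its relation to the quantum $K$-theory of flag varieties. Propositions~\ref{prop:residue} and~\ref{prop:maps} provide these in genus zero.

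\subsection{Future directions}
We prove the ring isomorphism and the higher genus identity only for Grassmannians, and we prove nothing outside type $A$. The Lagrangian and orthogonal Grassmannians are the natural next cases. Our proofs also compare two formulas, and do not construct a correspondence between the two Quot schemes. It would be valuable to have one. The appearance of Higgs fields suggests that it should involve Serre duality on the curve.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} defines the tautological classes and states a residue formula. In Section~\ref{sec:duality} we prove Theorem~\ref{thm:main}, assuming the residue formula and the comparison with stable maps. Theorems~\ref{thm:ring} and~\ref{thm:sum} are proved in Section~\ref{sec:ring}. The residue formula is proved in Section~\ref{sec:residue}, Theorem~\ref{thm:genus} in Section~\ref{sec:genus}, and the comparison with stable maps in Section~\ref{sec:maps}.

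\section{Preliminaries}\label{sec:prelim}

\subsection{Two quotient stacks}
Put
\[
G=\prod_{j=1}^m\GL_{r_j},\qquad M=\bigoplus_{j=1}^m\Hom(\C^{r_j},\C^{r_{j+1}}).
\]
We let $G$ act on $M$ in two ways. The first action is $\phi_j\mapsto g_{j+1}\phi_jg_j^{-1}$, with $g_{m+1}=1$. For the second, write $\C^{r_{j+1}}=\C^{r_{j-1}}\oplus B_j\oplus A_j$ and let $\phi_j\mapsto(g_{j-1}\oplus1\oplus1)\phi_jg_j^{-1}$. The quotient stacks $\fX$ and $\fX^!$ contain $X$ and $X^!$ as the open sets where all $\phi_j$ are injective.

Fix a word $w$. We identify $\C^{r_j}$ with $\C^{I_j}$, and $B_j$ and $A_j$ with the spans of the $\mathbf e_i$ having $w(i)=j$ and $w(i)=j+1$. Let $x_{j,i}$ be the $K$-theoretic Chern roots of $S_j$ on $\fX$, and let $y_{j,i}$ be the Chern roots of $V_j^\vee$ on $\fX^!$; in both cases $i\in I_j$. We set $x_{m+1,i}=1$ and
\[
\sfb_j=\prod_iy_{j,i},\qquad\sa_j=\prod_i(y_{j,i}+t).
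\]
The symbol $\Sym$ denotes the sum over the Weyl group of $G$.

\subsection{Stacky Schubert classes}\label{subsec:O}
Let $M_w^+\subset M$ consist of the $(\phi_j)$ that send each $\mathbf e_i$ into the span of the $\mathbf e_{i'}$ with $i'\le i$. Let $G^+\subset G$ be the Borel subgroup defined by the same condition. It preserves $M_w^+$ under the first action.

\begin{definition}
The class $\rO_w\in K(\fX)$ is the pushforward of the structure sheaf along the projective morphism $[M_w^+/G^+]\to\fX$.
\end{definition}

The source of this morphism is the zero locus of a regular section of a vector bundle on the flag bundle $[M/G^+]\to\fX$. The Koszul resolution and the Weyl character formula give
\begin{equation}\label{eq:O}
\rO_w=\Sym\prod_{j=1}^m\frac{\prod_{i\in I_j,\ i'\in I_{j+1},\ i<i'}\,(1-x_{j,i}/x_{j+1,i'})}{\prod_{i,i'\in I_j,\ i<i'}\,(1-x_{j,i}/x_{j,i'})}.
\end{equation}
This is a degenerate form of the weight functions of \cite{RTV}.

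Let $\widetilde X_w$ be the part of $[M^+_w/G^+]$ lying over $X$. It is a smooth irreducible projective variety. It parametrizes flags $S_\bullet$ together with a complete flag $(S_{j,i})_{i\in I_j}$ in each $S_j$, such that $S_{j,i}\subset S_{j+1,i}$, where $S_{m+1,i}=\langle\mathbf e_1,\dots,\mathbf e_i\rangle$. Its image lies in $X_w$, and over the Schubert cell the only choice is $S_{j,i}=S_j\cap S_{m+1,i}$. So $\widetilde X_w\to X_w$ is a resolution. Since Schubert varieties have rational singularities, $\rO_w|_X=\cO_w$.

For $m=1$ and $I_1=\{k+i-\lambda_i:1\le i\le r\}$, formula \eqref{eq:O} is the bialternant formula for the Grothendieck polynomial $G_\lambda(1-x_1,\dots,1-x_r)$. This is the class $\rO_\lambda$ of \cite{SZ1}.

\subsection{Stacky normal classes}
Define $M_w^-\subset M$ and $G^-\subset G$ by the opposite condition $i'\ge i$. The subspace $M_w^-$ is preserved by $\C^*$, and by $G^-$ under the second action.

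\begin{definition}
The class $\rZ_w\in H^*_{\C^*}(\fX^!)$ is the pushforward of the fundamental class along $[M_w^-/G^-]\to\fX^!$.
\end{definition}

Let $\nu_j(i)$ be the number of $i'<i$ with $w(i')=j$. Pushing forward the Euler class of $M/M^-_w$ along the flag bundle gives
\begin{equation}\label{eq:Z}
\rZ_w=\Sym\prod_{j=1}^m\prod_{i\in I_j}y_{j,i}^{\nu_j(i)}(y_{j,i}+t)^{\nu_{j+1}(i)}\,\frac{\prod_{i'\in I_{j-1},\ i'<i}\,(y_{j,i}-y_{j-1,i'})}{\prod_{i'\in I_j,\ i'<i}\,(y_{j,i}-y_{j,i'})}.
\end{equation}

Over $U\subset X^!$, the block $\C^{I_j}\to\C^{I_{j-1}}\oplus B_j=\C^{I_j}$ of $\phi_j$ is invertible and triangular. A unique element of $G^-$ makes all of these blocks the identity, and the remaining blocks then range over $U_w$. Since $M_w^-$ is irreducible, the part of $[M_w^-/G^-]$ over $X^!$ maps birationally onto $Z_w$. Therefore $\rZ_w|_{X^!}=[Z_w]$. For $m=1$, formula \eqref{eq:Z} reads
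\begin{equation}\label{eq:Zlambda}
\rZ_\lambda=\frac{\det\big(y_{i'}^{\,i-1}(y_{i'}+t)^{k-\lambda_i}\big)_{1\le i,i'\le r}}{\prod_{i<i'}(y_{i'}-y_i)}.
\end{equation}
This polynomial has degree at most $k$ in each variable.

\subsection{Towers of Quot schemes}\label{subsec:towers}
Let $W_j=\bigoplus_{\alpha\in J_j}W_\alpha$, for $1\le j\le m$, be direct sums of line bundles on $C$, with disjoint index sets $J_j$. Put $\gamma_\alpha=\deg W_\alpha$. The \emph{tower} $\quot_e(W)$ parametrizes subsheaves
\[
V_j\subset V_{j-1}\oplus W_j\qquad\text{of rank $\rho_j$ and degree $-e_j$},
\]
with $V_0=0$. It is an iterated relative Quot scheme, hence projective. It has the usual perfect obstruction theory \cite{MO,CKM}, with
\begin{equation}\label{eq:Tvir}
T^{\vir}=\sum_jR\pi_*\big(\cV_j^\vee\otimes(\cV_{j-1}+W_j-\cV_j)\big),
\end{equation}
where $\pi$ is the projection along $C$. The obstruction theory is equivariant for the torus that scales the summands $W_\alpha$. We regard the weight of $W_\alpha$ as a complex number $\tau_\alpha$.

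Both of our Quot schemes are towers. For the hyperquot scheme, take $V_j=S_{m+1-j}$, $W_1=\cO^{\oplus N}$, and $W_j=0$ for $j>1$. For the dual Quot scheme, take $W_j=\cB_j\oplus\cA_j$ and $e=-d$. Restricting the universal bundles to a point $p\in C$ gives maps from these schemes to $\fX$ and $\fX^!$. We pull back $\rO_w$ and $\rZ_w$ along these maps and keep their names. The resulting numbers do not depend on the points chosen.

\subsection{The residue formula}
Let $C=\bP^1$. Put $\sE(z)=z$ in cohomology and $\sE(z)=1-\exp(-z)$ in $K$-theory. For an array of integers $\underline e=(e_{j,i})$, with $1\le i\le\rho_j$, define
\[
\Xi_{\underline e}=\prod_{j,i}\frac{\prod_{i'\ne i}\sE(z_{j,i}-z_{j,i'})^{e_{j,i}-e_{j,i'}+1}}{\prod_{i'}\sE(z_{j,i}-z_{j-1,i'})^{e_{j,i}-e_{j-1,i'}+1}\prod_{\alpha\in J_j}\sE(z_{j,i}+\tau_\alpha)^{e_{j,i}+\gamma_\alpha+1}}\cdot\frac{dz_{j,i}}{2\pi\sqrt{-1}}.
\]
We integrate over the counterclockwise circles $|z_{j,i}|=R_j$, where $|\tau_\alpha|<R_1<\dots<R_m$. In $K$-theory we also require $R_m<1$. Let $\mathcal D_j=(\det R\pi_*\cV_j^\vee)^{-1}$.

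\begin{prop}\label{prop:residue}
Let $\Phi$ be a polynomial in the Chern roots of the $\cV_j^\vee|_p$, and let $F$ be a Laurent polynomial in the $K$-theoretic Chern roots of the $\cV_j|_p$, both symmetric in each group of variables. Then, for any integers $\ell_j$,
\begin{align*}
\int_{[\quot_e(W)]^{\vir}}\Phi&=\frac1{\prod_j\rho_j!}\sum_{\underline e}\oint\Phi(z)\,\Xi_{\underline e},\\
\chi^{\vir}\Big(\quot_e(W),F\cdot\prod_j\mathcal D_j^{\ell_j}\Big)&=\frac1{\prod_j\rho_j!}\sum_{\underline e}\oint F(x)\prod_{j,i}x_{j,i}^{\ell_j(e_{j,i}+1)}\,\Xi_{\underline e},
\end{align*}
where $x_{j,i}=\exp(-z_{j,i})$. The sums run over all integer arrays with $\sum_ie_{j,i}=e_j$, and only finitely many terms are nonzero.
\end{prop}

It matters that no inequality is imposed on $\underline e$, because the duality will replace $\underline e$ by $-\underline e$.

\section{The duality in genus zero}\label{sec:duality}
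In this section we set $t=1$ and relate $x_{j,i}$ to $y_{j,i}$ by \eqref{eq:mobius}. We will use the identities
\begin{equation}\label{eq:rules}
1-\frac{x}{x'}=\frac{y'-y}{y'(y+1)},\qquad1-x=\frac1{y+1},\qquad\frac{dx}{x}=\frac{dy}{y(y+1)}.
\end{equation}

\subsection{Schubert classes}

\begin{lemma}\label{lem:classes}
For every word $w$ we have $\rO_w=\rZ_w\cdot\prod_{j=1}^m\sa_j^{-n_{j+1}}$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:rules} to the product in \eqref{eq:O}. The differences $y'-y$ that appear are exactly those in \eqref{eq:Z}. The exponent of $y_{j,i}$ is
\[
\#\{i'\in I_j:i'<i\}-\#\{i'\in I_{j-1}:i'<i\}=\nu_j(i).
\]
The exponent of $y_{j,i}+1$ is
\[
\#\{i'\in I_j:i'>i\}-\#\{i'\in I_{j+1}:i'>i\}=\nu_{j+1}(i)-n_{j+1},
\]
because $w(i)\ne j+1$. The factor $\prod_j\sa_j^{-n_{j+1}}$ is symmetric, so it can be taken outside $\Sym$.
\end{proof}

\subsection{Invariants}
We prove the duality for arbitrary insertions and with level structure. Every $F\in K(\fX)$ can be written as
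\begin{equation}\label{eq:FPhi}
F(x)=\Phi(y)\prod_j\sfb_j^{-\beta_j}\sa_j^{-\alpha_j}
\end{equation}
with integers $\alpha_j,\beta_j$ and a symmetric polynomial $\Phi$.

\begin{theorem}\label{thm:general}
Let $F$ and $\Phi$ satisfy \eqref{eq:FPhi}, and let $-n_j<\ell_j<n_{j+1}$. For $1\le j\le m$, choose bundles on $\bP^1$ with
\begin{align*}
\rank\cB_j&=n_j+\ell_j,&\deg\cB_j&=d_j-d_{j-1}-2\ell_j+\beta_j,\\
\rank\cA_j&=n_{j+1}-\ell_j,&\deg\cA_j&=d_{j+1}-d_j-2(n_{j+1}-\ell_j)+\alpha_j.
\end{align*}
Then
\[
\chi\Big(\quot_d(\bP^1,X),\ F\cdot\prod_j(\det R\pi_*\cS_j^\vee)^{-\ell_j}\Big)=\int_{[\quot^!_d(\cB,\cA)]^{\vir}}\Phi\ \Big|_{t=1}.
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:residue} to the hyperquot scheme with $\tau=0$. The left side is $1/\prod_j r_j!$ times the sum, over integer arrays with $\sum_id_{j,i}=d_j$, of
\[
\oint F(x)\prod_{j,i}x_{j,i}^{\ell_j(d_{j,i}+1)}\frac{\prod_{i'\ne i}(1-x_{j,i}/x_{j,i'})^{d_{j,i}-d_{j,i'}+1}}{\prod_{i'}(1-x_{j,i}/x_{j+1,i'})^{d_{j,i}-d_{j+1,i'}+1}}\cdot\frac{-dx_{j,i}}{2\pi\sqrt{-1}\,x_{j,i}}.
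\]
Here $x_{m+1,i'}=1$ and $d_{m+1,i'}=0$. The tower begins with $S_m$, so we may take the contours to be $|x_{j,i}-1|=\epsilon_j$ with $1\gg\epsilon_1\gg\dots\gg\epsilon_m$.

Under \eqref{eq:mobius} these become the clockwise circles $|y_{j,i}+1|=1/\epsilon_j$. Reversing their orientation removes the sign of $-dx_{j,i}$. The new circles enclose $0$ and $-1$, and they grow with $j$. They can therefore be deformed to the contours of Proposition~\ref{prop:residue} for the dual Quot scheme.

Put $e_{j,i}=-d_{j,i}$ and apply \eqref{eq:rules}. The differences $y'-y$ contribute
\[
\prod_{j,i}\frac{\prod_{i'\ne i}(y_{j,i}-y_{j,i'})^{e_{j,i}-e_{j,i'}+1}}{\prod_{i'}(y_{j,i}-y_{j-1,i'})^{e_{j,i}-e_{j-1,i'}+1}},
\]
as they do in the formula for the dual Quot scheme. It remains to collect the powers of $y_{j,i}$ and $y_{j,i}+1$. In each of the two sums below, the first term comes from the numerator together with $dx/x$, the second from the denominator, the third from the level, and the last from $F$. The exponent of $y_{j,i}$ is
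\begin{multline*}
-(d_j-r_jd_{j,i}+r_j)+(d_{j-1}-r_{j-1}d_{j,i}+r_{j-1})+\ell_j(d_{j,i}+1)-\beta_j\\
=-(e_{j,i}+1)\rank\cB_j-\deg\cB_j.
\end{multline*}
The exponent of $y_{j,i}+1$ is
\begin{multline*}
-(r_jd_{j,i}-d_j+r_j)+(r_{j+1}d_{j,i}-d_{j+1}+r_{j+1})-\ell_j(d_{j,i}+1)-\alpha_j\\
=-(e_{j,i}+1)\rank\cA_j-\deg\cA_j.
\end{multline*}
These are the exponents in $\Xi_{\underline e}$ for $W_j=\cB_j\oplus\cA_j$ with weights $0$ and $1$. So the two sides agree term by term.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:classes}, the classes $F=\prod_i\rO_{w_i}$ and $\Phi=\prod_i\rZ_{w_i}$ satisfy \eqref{eq:FPhi} with $\beta_j=0$ and $\alpha_j=sn_{j+1}$. Theorem~\ref{thm:general} with $\ell=0$ gives the identity at $t=1$.

The class $V_{j-1}+\cB_j-V_j$ has rank and degree zero. By \eqref{eq:Tvir}, the dual Quot scheme therefore has virtual dimension
\[
\sum_j\chi(V_j^\vee\otimes\cA_j)=(s-1)\dim X-\sum_jd_j(n_j+n_{j+1})=s\dim X-\dim\quot_d(\bP^1,X).
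\]
Since $\rZ_w$ has degree $\dim X-|w|$, the integral is homogeneous of degree $\delta$ in $t$. The last assertion of the theorem is Proposition~\ref{prop:maps}.\qed

\begin{example}
Put $\mu_j=(d_j-d_{j-1})/n_j$, and suppose that $\lfloor\mu_j\rfloor-\lceil\mu_{j+1}\rceil\ge s-1\ge0$ for $1\le j\le m$. Take the $\cB_j$ balanced. Then every summand of $\cB_1\oplus\dots\oplus\cB_j$ has larger degree than every summand of $\cA_j$. So the dual Quot scheme is the single reduced point $V_j=\cB_1\oplus\dots\oplus\cB_j$, and its obstruction space has weight one. As $Z_w$ is linear near the origin of $U$, each $\rZ_w$ restricts to a power of $t$. Hence $\chi(\quot_d(\bP^1,X),\rO_{w_1}\cdots\rO_{w_s})=1$ for all words.
\end{example}

\section{The quantum $K$-ring}\label{sec:ring}
In this section $X=\Gr(r,N)$.

\subsection{Factorization algebras}
Let $P$ be a monic polynomial of degree $N$ over a ring $R$. Let $\Fac(P/R)$ be the universal $R$-algebra over which $P$ has a monic factor of degree $r$. It is generated by the coefficients of that factor, and it is a free $R$-module of rank $\binom Nr$. Symmetric polynomials in the $r$ roots of the factor define elements of it. For example, $K(X)=\Fac((x-1)^N/\Z)$, the roots being the Chern roots of $S$.

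We use three known results. In the last two, $\qk(X)=K(X)[[q]]$ is the completed ring, in which $\det S$ is a unit.
\begin{enumerate}[\normalfont(a)]
\item We have $\qh_{\C^*}(X)=\Fac\big((y^r(y+t)^k+(-1)^rQ)/\Z[t,Q]\big)$, with the elementary symmetric polynomials in the roots corresponding to the $c_i(V^\vee)$. The factorial Schur polynomials of the partitions in the $r\times k$ rectangle represent the Schubert classes, as they do classically \cite{Mi}. Consequently, a symmetric polynomial of degree at most $k$ in each variable represents the same class in the quantum and in the classical ring.
\item With $\mathcal Q$ the tautological quotient bundle, we have in $\qk(X)[v]$
\[
\wedge_vS\bullet\wedge_v\mathcal Q=(1+v)^N-\frac q{1-q}\,v^k(\wedge_vS-1)\bullet\det\mathcal Q;
\]
see \cite{GMSZ} or \cite[\S4.2]{SZ1}.
\item There is a ring homomorphism $K(\fX)\to\qk(X)$ that sends the $i$-th elementary symmetric polynomial in the $x$'s to $\wedge^iS$, and $\rO_\lambda$ to $\cO_\lambda$ \cite[\S4.1]{SZ1}.
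\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:ring}}
Put
\[
P=(x-1)^N+(-1)^kux^r,\qquad\mathcal R=\Fac(P/\Z[u]).
\]
We first identify $\mathcal R$ with $\qk^{\rm poly}(X)[(\det S)^{-1}]$.

The coefficient of $v^N$ in (b) gives $\det S\bullet\det\mathcal Q=1-q$. With $u=q/\det S$, relation (b) then reads
\[
\wedge_vS\bullet(\wedge_v\mathcal Q+uv^k)=(1+v)^N+uv^k.
\]
Setting $v=-1/x$, we see that the monic polynomial $x^r\wedge_{-1/x}S$ divides $P$. This defines a homomorphism $\varphi:\mathcal R\to\qk(X)$ with $\varphi(u)=q/\det S$.

The induced map $\mathcal R/(u)\to\qk(X)/(q)=K(X)$ is an isomorphism, and $q$ is not a zero divisor in $\qk(X)$. Hence $\ker\varphi\subset\bigcap_nu^n\mathcal R$, which is zero because $\mathcal R$ is free over $\Z[u]$.

The generators of $\mathcal R$ map into $\qk^{\rm poly}(X)[(\det S)^{-1}]$. Conversely, $\prod_i x_i$ is a unit of $\mathcal R$, because $P(0)=\pm1$. So the image contains $(\det S)^{-1}$ and $q$. It contains every $\cO_\lambda=\varphi(\rO_\lambda)$ by (c). This identifies $\mathcal R$, and shows that the left side of Theorem~\ref{thm:ring} is $\mathcal R[u^{-1}]$.

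The scheme $\operatorname{Spec}\mathcal R[u^{-1}]$ parametrizes relative effective divisors of degree $r$ on $\bP^1$ contained in the divisor $P=0$. This description does not refer to a coordinate. The substitution \eqref{eq:mobius} is an automorphism of $\bP^1_\Z$, and
\[
(y+1)^NP\Big(\frac y{y+1}\Big)=(-1)^ku\,\big(y^r(y+1)^k+(-1)^ru^{-1}\big).
\]
By (a), it induces an isomorphism $\mathcal R[u^{-1}]\cong\qh_{\C^*}(X)[Q^{-1}]/(t-1)$ with $u\mapsto Q^{-1}$.

Evaluating the factorization in (a) at $y=0$ and $y=-t$ shows that $\sfb$ and $\sa$ divide $Q$, so they are units. Our isomorphism sends $\det S=\prod_i x_i$ to $\sfb/\sa$, and hence $q$ to $\sfb/(\sa Q)$. By Lemma~\ref{lem:classes}, it sends $\cO_\lambda$ to $\rZ_\lambda/\sa^k$. Both $\rZ_\lambda$ and $\sa^k$ have degree at most $k$ in each variable. By (a), they represent $[Z_\lambda]$ and $[o]$ in the quantum ring.\qed

\subsection{Proof of Theorem~\ref{thm:sum}}
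We work first with the full diagonal torus $T$, with weights $\tau_1,\dots,\tau_N$. Represent each class in $H_T^*(X)$ by the unique symmetric polynomial in the $y_i$ of degree at most $k$ in each variable.

A fixed point $p$ is obtained from $o$ by removing a set $R$ of basis vectors of $B$ and adding a set $R'$ of basis vectors of $A$. Its class is the product of the polynomials $\prod_i(y_i+\tau_\alpha)$ over the basis vectors $\alpha$ not in $p$. Thus
\[
\frac{[p]}{[o]}=\prod_{i=1}^r\frac{\prod_{\alpha\in R}(y_i+\tau_\alpha)}{\prod_{\alpha\in R'}(y_i+\tau_\alpha)}.
\]
A $T$-stable subvariety $Z$ has class $\sum_p\epsilon_p(Z)[p]$, where the rational functions $\epsilon_p(Z)$ of $\tau$ are its equivariant multiplicities.

The variety $Z_\lambda\oplus Z_\mu$ is the product of $Z_\lambda$ and a translate $Z'_\mu$ of $Z_\mu$ that uses other rows and columns. Its fixed points are pairs of fixed points, and both $\epsilon_p$ and $[p]/[o]$ are multiplicative on such pairs. So
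\[
\frac{[Z_\lambda\oplus Z_\mu]}{[o]}=\frac{[Z_\lambda]}{[o]}\cdot\frac{[Z'_\mu]}{[o]}
\]
as rational functions. Now restrict to $\C^*$, where $[Z_\mu']=[Z_\mu]$, and set $t=1$. By Lemma~\ref{lem:classes}, the right side is $\rO_\lambda\rO_\mu$. This polynomial has degree at most $\lambda_1+\mu_1\le k$ in each $x_i$. Such polynomials map isomorphically onto $K(X)$, so it equals $\sum_\nu N_{\lambda,\mu}^{\nu,0}\rO_\nu$. Apply Lemma~\ref{lem:classes} again and restore $t$ by homogeneity.\qed

\section{The residue formula}\label{sec:residue}
In this section, we prove Proposition~\ref{prop:residue}.

\subsection{Cancellation of repeated poles}

\begin{lemma}\label{lem:cancel}
Let $\sF$ be holomorphic near $c\in\C$, with a simple zero at $c$. Let $H(z,z')$ be a holomorphic function near $(c,c)$ times integer powers of $z-c$ and $z'-c$, and suppose that $H(z,z)=0$. Then for every integer $n$,
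\[
\sum_{e+e'=n}\Res_{z=c}\Res_{z'=c}\ \sF(z)^{-e}\sF(z')^{-e'}H(z,z')\,dz'\,dz=0.
\]
\end{lemma}

\begin{proof}
Use the coordinates $v=\sF(z)$ and $v'=\sF(z')$, and write $H\,dz'\,dz=\widetilde H(v,v')\,dv'\,dv$. The left side is the sum of the coefficients of $\widetilde H$ in total degree $n-2$. This is a coefficient of $\widetilde H(v,v)=0$.
\end{proof}

\subsection{Reduction to distinct poles}
For either choice of $\sE$, and for integers $e_1,\dots,e_\rho$ with sum $e$, we have
\begin{equation}\label{eq:roots}
\prod_{i\ne i'}\sE(z_i-z_{i'})^{e_i-e_{i'}}=(-1)^{(\rho-1)e}\cdot\begin{cases}1&\text{in cohomology},\\ \prod_ix_i^{\rho e_i-e}&\text{in $K$-theory}.\end{cases}
\end{equation}
So the only poles of $\Xi_{\underline e}$ in the variable $z_{j,i}$ inside its circle are at the points $z_{j-1,i'}$ and $-\tau_\alpha$ with $\alpha\in J_j$. Call these the poles of step $j$. They all disappear when $e_{j,i}$ is sufficiently negative compared with the $e_{j-1,i'}$ and the $-\gamma_\alpha$. By induction on $j$, the $e_{j,i}$ are bounded below on the nonzero terms. Their sums are fixed, so there are finitely many such terms. Both sides of Proposition~\ref{prop:residue} are therefore continuous in $\tau$, and we may assume that the $\tau_\alpha$ are distinct.

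We now shrink the contours in the order $j=1,2,\dots,m$. Suppose that the variables of step $j-1$ have been confined to small neighbourhoods of distinct points $-\tau_\alpha$, with $\alpha\in J_1\cup\dots\cup J_{j-1}$. Then the poles of step $j$ are distinct. Fix the variables and degrees of all other steps. By \eqref{eq:roots}, the integrand has the form
\[
H(z_{j,1},\dots,z_{j,\rho_j})\prod_i\sF(z_{j,i})^{-e_{j,i}}.
\]
Here $\sF$ is holomorphic on $|z|\le R_j$, with simple zeros exactly at the poles of step $j$. Indeed, the factors involving step $j+1$ are units on this disc, because $R_{j+1}>R_j$. The function $H$ depends on the $e_{j,i}$ only through $e_j$. It has no poles other than those of step $j$, and it vanishes when two of its arguments agree.

The integral over the variables of step $j$ is a sum of residues, indexed by the maps that assign a pole to each variable. After summing over the $e_{j,i}$, Lemma~\ref{lem:cancel} shows that only injective maps contribute. We replace the contour of each $z_{j,i}$ by a small circle around its assigned pole and pass to step $j+1$.

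By symmetry, the $\rho_j!$ injections with a given image contribute equally. The right side of Proposition~\ref{prop:residue} thus becomes a sum over subsets
\[
K_j\subset K_{j-1}\sqcup J_j,\qquad|K_j|=\rho_j,\qquad K_0=\emptyset,
\]
and over degrees $(e_{j,\alpha})_{\alpha\in K_j}$. For $\alpha\in J_j$, set $z_{j-1,\alpha}=-\tau_\alpha$ and $e_{j-1,\alpha}=-\gamma_\alpha$. For $\alpha\in K_j$, put
\[
\zeta_{j,\alpha}=z_{j,\alpha}-z_{j-1,\alpha},\qquad l_{j,\alpha}=e_{j,\alpha}-e_{j-1,\alpha}.
\]
Near $\zeta=0$, the integrand is a holomorphic function times $\prod\sE(\zeta_{j,\alpha})^{-l_{j,\alpha}-1}$, and the corresponding term is its residue at $\zeta=0$. It vanishes unless all $l_{j,\alpha}\ge0$.

\subsection{Localization}
We compare this sum with the virtual localization formula \cite{GP,Qu}. At a torus-fixed point, $V_j=\bigoplus_{\alpha\in K_j}V_{j,\alpha}$ for subsets $K_j$ as above. Here $V_{j,\alpha}$ is a subsheaf of some colength $l_{j,\alpha}$ in $V_{j-1,\alpha}$, or in $W_\alpha$ if $\alpha\in J_j$. The fixed components are therefore the products $\prod_{j,\alpha}\bP^{l_{j,\alpha}}$.

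On such a component, $\cV_{j,\alpha}^\vee$ is the external product of $\cO(e_{j,\alpha})$ and a line bundle with equivariant Chern class $z_{j,\alpha}$, where the $\zeta_{j,\alpha}$ are the hyperplane classes. Since $\chi(\bP^1,\cO(n))=n+1$, the factors of $\Xi_{\underline e}$ correspond to the nontrivial summands of \eqref{eq:Tvir}. The fixed part of $T^{\vir}$ is the tangent bundle of the component. The inverse Euler class of the moving part, or the Chern character of its $K$-theoretic version, is the product of all factors other than the $\sE(\zeta_{j,\alpha})^{-l_{j,\alpha}-1}$. Finally,
\[
\int_{\bP^l}\phi(\zeta)=\Res_{\zeta=0}\frac{\phi(\zeta)\,d\zeta}{\zeta^{l+1}},\qquad\int_{\bP^l}\phi(\zeta)\operatorname{td}(\bP^l)=\Res_{\zeta=0}\frac{\phi(\zeta)\,d\zeta}{(1-\exp(-\zeta))^{l+1}}.
\]
So the contribution of each fixed component is the residue found above. This proves Proposition~\ref{prop:residue}.\qed

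\section{The duality in higher genus}\label{sec:genus}
In this section $m=1$ and $\bar g=g-1$. For $g\ge2$ the integrands have poles on the diagonals, so we replace the contour integrals by sums over the roots of a polynomial. We treat the two sides of Theorem~\ref{thm:genus} in parallel, with distinct generic weights $\tau_\alpha$.
\begin{itemize}
\item In the \emph{$K$-theoretic case}, $W=\cO^{\oplus N}$, $e=d$, and the insertion is $F=\prod_i\rO_{\lambda^i}\cdot(\det\cS_p)^c$.
\item In the \emph{cohomological case}, $W=\cB\oplus\cA$, $e=-d$, and the insertion is $\Omega\Phi$ with $\Phi=\prod_i\rZ_{\lambda^i}$. We set $t=1$ in the polynomials that define $\Omega$ and $\Phi$.
\end{itemize}
Put $f(z)=\prod_\alpha\sE(z+\tau_\alpha)$. Let $\sF=f/x^r$ in the first case, where $x=\exp(-z)$, and let $\sF=f$ in the second. In both cases put $\eta=\sF'/\sF$, the derivative being taken in $z$, and $\eta_i=\eta(z_i)$.

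\subsection{Fixed loci}
The fixed components are indexed by an $r$-subset $\{\alpha_1,\dots,\alpha_r\}$ of the summands of $W$ and by degrees $e_i$ with sum $e$. They are the products of symmetric powers $\prod_iC^{(e_i+\gamma_{\alpha_i})}$, and they are unobstructed \cite{MO}. On such a component, $\cV^\vee=\bigoplus_i\cL_i$ with
\[
c_1(\cL_i)=z_i+\sum_h\psi_i^h\xi_h+e_i[\mathrm{pt}],
\]
where the classes $\psi_i^h$ are pulled back from the $i$-th factor of $(\operatorname{Pic}C)^r$. Write $\theta(\psi)=\sum_{h\le g}\psi^h\psi^{h+g}$. We use three standard facts.

First, if $c_1(\cL)=z+\sum_h\psi^h\xi_h+n[\mathrm{pt}]$, then Grothendieck--Riemann--Roch gives $\operatorname{ch}R\pi_*\cL=\exp(z)(n-\bar g-\theta(\psi))$. So the product of $\sE$ over the Chern roots of $R\pi_*\cL$ is
\begin{equation}\label{eq:GRR}
\sE(z)^{n-\bar g}\exp\big(-\theta(\psi)\,\sE'(z)/\sE(z)\big).
\end{equation}
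Second, if $\zeta$ is the class of $C^{(n-1)}\subset C^{(n)}$, then Poincar\'e's formula gives
\[
\int_{C^{(n)}}\phi(\zeta,\psi)=\Res_{\zeta=0}\int_{\operatorname{Pic}}\phi(\zeta,\psi)\,\zeta^{-(n-\bar g)}\exp(\theta(\psi)/\zeta)\,d\zeta.
\]
Third, for any $r\times r$ matrix $\Lambda$,
\[
\int_{\operatorname{Pic}^r}\exp\Big(\sum_{h\le g}\sum_{i,i'}\Lambda_{ii'}\psi_i^h\psi_{i'}^{h+g}\Big)=(\det\Lambda)^g.
\]

By the first two facts, the contribution of a fixed component is found as follows. Multiply the insertion by \eqref{eq:GRR} for each $\cL_i\otimes\cL_{i'}^\vee$ with $i\ne i'$, and divide by \eqref{eq:GRR} for each $\cL_i\otimes W_\alpha$. Then integrate over $\operatorname{Pic}^r$ and take the residue at $z_i=-\tau_{\alpha_i}$. In $K$-theory, the factors with $\alpha=\alpha_i$ also account for the Todd class of the component.

In the $K$-theoretic case, $(\sE'/\sE)(z)+(\sE'/\sE)(-z)=-1$. The pairs $i\ne i'$ therefore contribute the exponential of
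\[
\sum_{i<i'}\theta(\psi_i-\psi_{i'})=r\sum_i\theta(\psi_i)-\theta\Big(\sum_i\psi_i\Big).
\]
Since $\eta=f'/f+r$, we get
\[
\Lambda_{ii'}=\eta_i\delta_{ii'}-1,\qquad\det\Lambda=\prod_i\eta_i\cdot\Big(1-\sum_i\frac1{\eta_i}\Big).
\]

In the cohomological case, the exponentials of the pairs cancel. We have $\sfb_h=\sfb\sum_i\psi_i^h/z_i$ and $\sa_h=\sa\sum_i\psi_i^h/(z_i+1)$. These classes are odd, so
\[
\Omega=(\sa\sfb)^g\exp\Big(-\sum_{h\le g}\sum_{i,i'}\frac{\psi_i^h\psi_{i'}^{h+g}}{z_i(z_{i'}+1)}\Big).
\]
Hence
\[
\Lambda_{ii'}=\eta_i\delta_{ii'}-\frac1{z_i(z_{i'}+1)},\qquad\det\Lambda=\prod_i\eta_i\cdot\Big(1-\sum_i\frac1{z_i(z_i+1)\eta_i}\Big).
\]

\subsection{Summing over degrees}
By \eqref{eq:roots}, once $e$ is fixed, the individual degrees enter only through $\prod_i\sF(z_i)^{-e_i}$. The pole in $z_i$ has order at most $e_i+\gamma_{\alpha_i}+1$, so we may sum over all integers $e_i$. If $H$ is meromorphic at $-\tau_\alpha$, then using $\sF$ as a coordinate gives
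\[
\sum_{n\in\Z}u^n\Res_{z=-\tau_\alpha}\sF(z)^{-n}H(z)\,dz=\frac{H(z(u))}{\eta(z(u))},
\]
where $z(u)$ is the solution of $\sF(z)=u$ near $-\tau_\alpha$. The equation $\sF=u$ is a polynomial equation $P_u=0$ of degree $N$, in $x$ or in $z$ respectively, so these are all of its solutions.

Each invariant is therefore $(-1)^{(r-1)d}$ times the coefficient of $u^e$ in a sum over the $r$-subsets of the roots of $P_u$. In the $K$-theoretic case the summand is
\begin{equation}\label{eq:sumK}
F\cdot\prod_ix_i^{-d}f(z_i)^{\bar g}\cdot\bigg(\frac{\prod_i\eta_i}{\prod_{i\ne i'}(1-x_i/x_{i'})}\bigg)^{\bar g}\Big(1-\sum_i\frac1{\eta_i}\Big)^g.
\end{equation}
In the cohomological case it is
\begin{equation}\label{eq:sumH}
\Phi\cdot\prod_i\frac{f(z_i)^{\bar g}}{\prod_\alpha(z_i+\tau_\alpha)^{\gamma_\alpha}}\cdot\bigg(\frac{\prod_i\eta_i}{\prod_{i\ne i'}(z_i-z_{i'})}\bigg)^{\bar g}\Big(\sa\sfb-\sum_i\frac{\sa\sfb}{z_i(z_i+1)\eta_i}\Big)^g.
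\end{equation}

\begin{lemma}\label{lem:laurent}
Both sums are Laurent polynomials in $u$, with coefficients that are entire functions of $\tau$.
\end{lemma}

\begin{proof}
Let $R$ be the ring of such Laurent polynomials. We may take $P_u$ to be monic over $R$. A subset of the roots gives a factorization $P_u=P_1P_2$. Call a function \emph{regular} if it is a polynomial over $R$ in the coefficients of $P_1$ and $P_2$. Let $\Delta$ be the resultant of $P_1$ and $P_2$.

In the first case $\prod_ix_i$ is a regular unit, and $f(z_i)=ux_i^r$. In the second case $f(z_i)=u$, so each $\prod_i(z_i+\tau_\alpha)$ is a regular unit. In both cases $\prod_i\eta_i$ is a unit times the product of $P_u'$ over the chosen roots. So the quantity raised to the power $\bar g$ in the large parentheses is a unit times $\Delta$.

Put $D=u\,\partial/\partial u$, so that $Dz_i=1/\eta_i$. The quantities raised to the power $g$ are then
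\[
1+D\log\prod_i x_i\qquad\text{and}\qquad\sa\sfb-\sa\,D\sfb+\sfb\,D\sa.
\]
The equation $DP_u=P_2\,DP_1+P_1\,DP_2$ is a linear system for the coefficients of $DP_1$ and $DP_2$, with determinant $\pm\Delta$. By Cramer's rule, both quantities become regular after multiplication by $\Delta$.

Each summand is therefore $\phi/\Delta$ with $\phi$ regular. The sum of $\phi/\Delta$ over all $r$-subsets is an alternating polynomial in the $N$ roots divided by their Vandermonde determinant. It is a symmetric polynomial in the roots, and so lies in $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:genus}}
By Lemma~\ref{lem:laurent}, we may specialize $\tau$ before extracting coefficients. Put
\[
\Theta=\bigg(\frac{\prod_i(Ny_i+r)}{\prod_{i\ne i'}(y_i-y_{i'})}\bigg)^{\bar g}\Big(1-\sum_i\frac1{Ny_i+r}\Big)^g.
\]

In the $K$-theoretic case, set $\tau=0$ and apply \eqref{eq:mobius}. Then
\[
f=(y+1)^{-N},\qquad\sF=\frac1{y^r(y+1)^k},\qquad\eta=Ny+r,
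\]
and $F=\Phi\,\sfb^c\sa^{-c-sk}$ by Lemma~\ref{lem:classes}. Using \eqref{eq:rules}, the summand \eqref{eq:sumK} becomes
\[
\Phi\,\Theta\cdot\sfb^{\,c-d+(r-1)\bar g}\,\sa^{\,d-c-sk-(k+1)\bar g}.
\]

In the cohomological case, give $\cB$ weight $0$ and $\cA$ weight $1$, and write $z=y$. Then
\[
f=\sF=y^r(y+1)^k,\qquad\eta=\frac{Ny+r}{y(y+1)},
\]
and the summand \eqref{eq:sumH} becomes
\[
\Phi\,\Theta\cdot\sfb^{\,r\bar g+1-\deg\cB}\,\sa^{\,k\bar g+1-\deg\cA}.
\]

For the degrees in Theorem~\ref{thm:genus}, the two summands are equal. The two functions $\sF$ are reciprocal, so the two Laurent polynomials are exchanged by $u\mapsto u^{-1}$. The coefficient of $u^d$ in the first is thus the coefficient of $u^{-d}$ in the second. This is the theorem at $t=1$.

Finally, the integrand $\Omega\Phi$ has degree $2rg+\sum_i(rk-|\lambda^i|)$, and the dual Quot scheme has virtual dimension $r(\deg\cA+\deg\cB)-Nd-rk\bar g$. The difference is $\delta$.\qed

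\section{Comparison with stable maps}\label{sec:maps}
We return to an arbitrary flag variety $X$ and write $\quot=\quot_d(\bP^1,X)$. For Grassmannians, the next statement is proved in \cite{SZ1} by wall-crossing. We use general translates instead, in the spirit of the cohomological arguments of \cite{Ber,CF}.

\begin{prop}\label{prop:maps}
For all words $w_1,w_2,w_3$,
\[
\chi(\quot,\rO_{w_1}\rO_{w_2}\rO_{w_3})=\langle\cO_{w_1},\cO_{w_2},\cO_{w_3}\rangle_{0,3,d}.
\]
\end{prop}

Fix distinct points $p_1,p_2,p_3\in\bP^1$.

\begin{lemma}\label{lem:smooth}
The morphism $\GL_N^3\times\quot\to\fX^3$, given by $(g,S_\bullet)\mapsto(g_i\cdot S_\bullet|_{p_i})_i$, is smooth.
\end{lemma}

\begin{proof}
It is a base change of $\quot\to[\fX/\GL_N]^3$. This map factors through the stack $\mathcal M$ of chains of vector bundles $S_1\to\dots\to S_{m+1}$ on $\bP^1$ whose maps $\phi_j$ are injective as maps of sheaves. The map $\quot\to\mathcal M$ is a $\GL_N$-torsor over an open substack, because the trivial bundle on $\bP^1$ is rigid.

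The obstructions to smoothness of the restriction map $\mathcal M\to[\fX/\GL_N]^3$ lie in $\mathbb H^2(\mathcal C(-p_1-p_2-p_3))$, where $\mathcal C$ is the complex in degrees $0$ and $1$
\[
\bigoplus_{j\le m+1}\mathcal{E}nd(S_j)\longrightarrow\bigoplus_{j\le m}\mathcal Hom(S_j,S_{j+1}),\qquad(\vartheta_j)\longmapsto(\vartheta_{j+1}\phi_j-\phi_j\vartheta_j).
\]
This group is $H^1$ of the twisted cokernel. At the generic point the $\phi_j$ are injective, so one can solve for $\vartheta_2,\vartheta_3,\dots$ in turn, and the differential is surjective. The cokernel is therefore a torsion sheaf, and its $H^1$ vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:maps}]
Let $Y\to\GL_N^3\times\quot$ be the pullback of $\prod_i[M^+_{w_i}/G^+]\to\fX^3$. By Lemma~\ref{lem:smooth}, $Y$ is smooth of the expected dimension. For general $g\in\GL_N^3$, the fibre $Y_g$ is then smooth, projective and of the expected dimension, or empty. It is cut out by a regular section on a flag bundle over $\quot$, so the Koszul resolution gives
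\[
\chi(Y_g,\cO)=\chi(\quot,\rO_{w_1}\rO_{w_2}\rO_{w_3}).
\]

Let $Y^\circ\subset Y$ be the part lying over the dense open set $\mathrm{Mor}_d(\bP^1,X)\subset\quot$. We claim that it is dense. The map $Y\to\prod_i[M_{w_i}^+/G^+]$ is smooth with irreducible target, so the preimage of $\prod_i\widetilde X_{w_i}$ is dense in $Y$. This preimage is smooth over $\quot$, because $\GL_N$ is transitive on $X$. The claim follows. By a dimension count, $Y_g^\circ$ is dense in $Y_g$ for general $g$.

Make the same construction with $\overline M_{0,3}(X,d)$ in place of $\quot$. This stack is smooth and proper, and $\mathrm{Mor}_d(\bP^1,X)$ is the complement of its boundary divisor \cite{FP}. The map $\GL_N^3\times\overline M_{0,3}(X,d)\to X^3$ is smooth by homogeneity. We obtain a smooth proper Deligne--Mumford stack $Y'_g$ that contains the same dense open set $Y_g^\circ$. Since $\rO_w|_X=\cO_w$, we have
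\[
\chi(Y_g',\cO)=\langle\cO_{w_1},\cO_{w_2},\cO_{w_3}\rangle_{0,3,d}.
\]
The coarse space of $Y_g'$ has quotient singularities, hence rational singularities, and it is birational to $Y_g$ component by component. Therefore $\chi(Y_g',\cO)=\chi(Y_g,\cO)$.
\end{proof}

\end{document}
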